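\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}

\title{Geodesically Convex Optimization with\\ Logarithmic Dependence on the Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
General methods for geodesically convex (g-convex) optimization take time polynomial in the distance $D$ to a solution. Under negative curvature, black-box methods cannot avoid this. We show that the dependence drops to $\poly(\log D)$ for a large class of problems on positive definite matrices. The class consists of convex functions of the log-determinants $\log\det X_i$ and, monotonically, of the log-traces $\log\tr(X_iAX_j^{-1}A^*)$. We minimize such functions to accuracy $\eps$ with a number of operations polynomial in the dimensions and in $\log(D/\eps)$. In particular, Brascamp--Lieb constants with binary exponents, and operator scalings with prescribed marginals, can be computed with $\poly(b,\log(1/\eps))$ arithmetic operations, where $b$ is the input length. This settles two open problems on scaling algorithms in the real arithmetic model. The main tool is a step that travels an arbitrarily long distance at a cost logarithmic in that distance.
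\end{abstract}

\section{Introduction}

\citet{ZS16} gave the first global complexity bounds for general g-convex optimization. Their bounds involve the diameter $D$ of the domain and a curvature factor $\zeta\approx1+D\sqrt{|\kappa|}$, where $\kappa$ bounds the sectional curvature from below. Ten years of work have improved the dependence on the accuracy from polynomial to logarithmic. The dependence on $D$ has remained polynomial.

In a vector space, the ellipsoid method and interior-point methods depend on $D$ only through $\log D$. This is why linear and geometric programs are tractable even though their solutions can be exponentially far away. The same issue arises on positive definite matrices, where the best available bounds on $D$ for several central problems are exponential in the input length. We ask whether those problems can be solved at a cost logarithmic in $D$.

We answer this question for problems of the form
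\begin{equation}\label{eq:main}
\min_{X\in\Mc}\ F(X)=\varphi\Big(\big(\log\tr(XA_aX^{-1}A_a^*)\big)_{a=1}^m,\ \big(\log\det X_v\big)_{v=1}^k\Big).
\end{equation}
Here $\Mc$ is the manifold of block-diagonal positive definite $n\times n$ matrices $X=\diag(X_1,\dots,X_k)$. The function $\varphi$ is convex, and nondecreasing in its first $m$ arguments. We call \eqref{eq:main} a \emph{matrix geometric program}. Our main result is that it can be solved with $\poly(n,m,\log(D/\eps))$ operations, so that curvature costs only a polynomial in $\log\zeta$.

\subsection{Related work and motivating examples}

The open problem of \citet{CMB23} asks for a method of cost $\poly(\zeta,n)\log(1/\eps)$. It was recently solved on locally symmetric spaces \citep{Ell26}. The factor $\zeta$ cannot be removed in the oracle model. Deterministic first-order methods need $\widetilde\Omega(\zeta)$ queries, also on positive definite matrices \citep{CB22,CB23}; see \citet{Cri26} and \citet{Wu26} for tight bounds on hyperbolic space.

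Methods that use the structure of the objective have met the same obstacle. The box-constrained Newton methods of \citet{AGLOW18} and \citet{BFGOWW19} move a bounded distance per step. The interior-point methods of \citet{HNW23} also have bounds polynomial in $D$, and \citet{CNW26} show that negative curvature obstructs the barriers needed to do better.

Problem \eqref{eq:main} contains many standard applications of g-convexity. With $1\times1$ blocks it contains geometric programming \citep{BKVH07}. With larger blocks it contains Tyler's estimator, Student-$t$ covariance estimation and robust Kronecker covariance models \citep{Wie12,SH15}.

Two further examples show why $\log D$ matters. The first is the Brascamp--Lieb constant, whose g-convex formulation is studied by \citet{SVY18}. The algorithm of \citet{GGOW18} is polynomial in the common denominator of the exponents, and they leave open a bound polynomial in their bit length. The second is operator scaling with prescribed marginals. The algorithm of \citet{Fra18} is polynomial in $1/\eps$, and a bound polynomial in $\log(1/\eps)$ is left open there. The general bounds of \citet{BFGOWW19} are exponential in the input length for both problems. Polynomial bounds were known in special cases, notably uniform marginals \citep{AGLOW18} and rank-one data \citep{SV19,DR24}. In the rank-one case the problem reduces to Euclidean convex optimization.

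Our method borrows three ideas. Rescaling across the largest gap in the marginals, as far as progress continues, is due to \citet{LSW00} for matrices; \citet{DR24} extended it to frames. Refining an almost invariant subspace through a Riccati equation goes back to \citet{Ste73}. Our local step is a regularized Newton step \citep[see][]{Mis23}. The commutator identity that links these ideas is familiar from the study of moment maps \citep{Kir84,Nes84}.

\subsection{Contributions}

\begin{list}{--}{\leftmargin=1em}
\item We construct a \emph{long step} on the cone of positive definite matrices (Lemma~\ref{lem:long}). Whenever a regularized Newton step stalls, the long step makes definite progress, using $O(\log D)$ least-squares solves.
\item We prove that matrix geometric programs can be solved at a cost polynomial in $\log(D/\eps)$ (Theorems~\ref{thm:core}, \ref{thm:reg} and \ref{thm:general}). To our knowledge, no earlier method achieves this even for the basic objective in Definition~\ref{def:td}.
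\item We deduce polynomial arithmetic bounds for Brascamp--Lieb constants and for operator scaling with prescribed marginals (Corollaries~\ref{cor:bl} and \ref{cor:op}).
\end{list}

All our bounds count operations on real numbers, as in \citet{ZS16} and \citet{CMB23}. We do not claim polynomial bit complexity. When $D$ is exponential, the entries of a solution can have exponentially many binary digits.

\begin{table}[ht]\small\centering
\begin{tabular}{llll}
Objective & Method & Cost & Source\\ \hline\hline
Lipschitz g-convex & subgradient & $\zeta D^2/\eps^2$ & \citet{ZS16}\\
Lipschitz g-convex & any deterministic first-order & $\widetilde\Omega(\zeta)$ & \citet{CB23}\\
norm on a group orbit & box-constrained Newton & $\poly(D,\log\frac1\eps)$ & \citet{BFGOWW19}\\ \hline
trace--determinant & Newton with long steps & $\log^2(D/\eps)$ & Theorem~\ref{thm:reg}\\
problem \eqref{eq:main} & the above, with cutting planes & $\poly\log(D/\eps)$ & Theorem~\ref{thm:general}\\
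Brascamp--Lieb & Newton with long steps & $\poly(b,\log\frac1\eps)$ & Corollary~\ref{cor:bl}\\
prescribed marginals & Newton with long steps & $\poly(b,\log\frac1\eps)$ & Corollary~\ref{cor:op}
\end{tabular}
\caption{\textbf{Earlier and new bounds.} $D$: distance to a solution; $\zeta$: curvature factor, of order $1+D$ on positive definite matrices; $b$: input length. Dependence on dimensions and on the scale of the objective is omitted.}
\end{table}

\section{Background}

\subsection{Geometry of Positive Definite Matrices}

We work over $\mathbb R$ or $\mathbb C$, with fixed block sizes $n_1+\dots+n_k=n$. Let $\Gc$ be the space of block-diagonal matrices and $\Hc\subset\Gc$ its Hermitian part, so that $\Mc\subset\Hc$. For tuples of matrices we write $\ip BC=\operatorname{Re}\sum_a\tr(B_a^*C_a)$, and $\|\cdot\|$ is the associated Frobenius norm. Matrices act on tuples componentwise. For example, $[Z,B]=(ZB_a-B_aZ)_a$. We often use
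\[
\|[Z,B]\|\le2\|Z\|\|B\|,\qquad \ip{[Z,B]}C=\ip B{[Z^*,C]}.
\]

The distance $d(X,X')=\|\log(X^{-1/2}X'X^{-1/2})\|$ makes $\Mc$ a Hadamard manifold. A \emph{frame} at $X$ is a matrix $g\in\Gc$ with $X=g^*g$. The geodesics through $X$ are the curves $X(t)=g^*e^{tZ}g$ with $Z\in\Hc$, and their speed is $\|Z\|$. A frame therefore identifies the tangent space with $\Hc$. A function is g-convex if it is convex along all geodesics. If it is also differentiable, then
\begin{equation}\label{eq:cvx}
f(X)\le f(X')+\|\nabla f(X)\|\,d(X,X').
\end{equation}

\subsection{Function Classes}

Let $B=gAg^{-1}$. After a unitary change of frame we may assume $Z=\diag(z_1,\dots,z_n)$, and then
\begin{equation}\label{eq:exp}
\tr\big(X(t)A_aX(t)^{-1}A_a^*\big)=\sum_{i,j}|(B_a)_{ij}|^2e^{t(z_i-z_j)}.
\end{equation}
So this trace and its logarithm are g-convex. Each $\log\det X_v$ is affine along geodesics. Hence \eqref{eq:main} is g-convex. Placing a matrix in the $(i,j)$ block of $A_a$ produces the terms $\tr(X_iAX_j^{-1}A^*)$.

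\begin{definition}[Trace--determinant function]\label{def:td}
Given $A=(A_1,\dots,A_m)$ and a real matrix $\Theta=\diag(\theta_1I_{n_1},\dots,\theta_kI_{n_k})$, let
\[
f(X)=\sum_{a=1}^m\tr(XA_aX^{-1}A_a^*)-\sum_{v=1}^k\theta_v\log\det X_v .
\]
The \emph{size} of $f$ is $S=\max\{2,\|A\|^2+\|\Theta\|\}$. We call $f$ \emph{balanced} if $\tr\Theta=0$.
\end{definition}

These are the Kempf--Ness functions of quiver representations \citep{Kin94}. By \eqref{eq:exp}, the gradient in the frame $g$ is the matrix $\mu(B)\in\Hc$ defined by
\[
\ip{\mu(B)}Z=\ip B{[Z,B]}-\ip\Theta Z\qquad(Z\in\Hc),
\]
and the Hessian is $Z\mapsto\|[Z,B]\|^2$. Explicitly, $\mu(B)+\Theta$ is the block-diagonal part of $\sum_a(B_aB_a^*-B_a^*B_a)$. Since $\mu$ is quadratic, every tuple $E$ satisfies
\begin{equation}\label{eq:quad}
\ip{\mu(B+E)}Z=\ip{\mu(B)}Z+2\ip E{[Z,B]}+\ip E{[Z,E]} .
\end{equation}

\subsection{Model of Computation}

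An \emph{operation} is an addition, subtraction, multiplication, division, square root or comparison of real numbers. There is no floor function. Theorem~\ref{thm:general} alone also counts three other primitives as operations: a subgradient query to $\varphi$, a scalar $\exp$ or $\log$, and the evaluation of a point on the geodesic between two given points.

\section{Convergence Rates with Long Steps}

When all blocks are scalars, the method of \citet{LSW00} sorts the entries of the gradient and splits them at the largest gap. It then rescales one side until the gradient has changed appreciably. Two difficulties arise for matrices.

\begin{itemize}
\item \textbf{Directions must be known very precisely.} Geodesics diverge exponentially. To travel a distance $D$, one needs the splitting subspace to accuracy $e^{-D}$. The gradient reveals it only roughly.
\item \textbf{The gradient norm is unstable.} Near a solution, the Hessian can be far larger than the gradient. A small correction of the subspace can then increase the gradient norm enormously.
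\end{itemize}

We handle the second difficulty by measuring the gradient in a norm that discounts directions of large Hessian. For the first, we show that the spectral gap itself makes the equation for the subspace well conditioned. The Gauss--Newton method then doubles the number of correct digits at each iteration.

\subsection{The Short Step and the Long Step}

Throughout this subsection $f$ is balanced, $n\ge2$, $X=g^*g$ and $B=gAg^{-1}$. Let $Y\in\Hc$ solve the linear system
\begin{equation}\label{eq:newton}
\ip{\mu(B)}Z=\ip YZ+\ip{[Y,B]}{[Z,B]}\qquad\text{for all }Z\in\Hc .
\end{equation}
Put $K=[Y,B]$ and $h=\|K\|$. Our potential is the regularized Newton decrement
\begin{equation}\label{eq:nu}
\nu(B)=\sqrt{\|Y\|^2+h^2}=\max_{0\ne Z\in\Hc}\frac{\ip{\mu(B)}Z}{\sqrt{\|Z\|^2+\|[Z,B]\|^2}} .
\end{equation}
The second expression gives a convenient test. By Cauchy--Schwarz, for any tuple $B'$,
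\begin{equation}\label{eq:test}
\ip{\mu(B')}Z\le s_1\|Z\|+s_2\|[Z,B']\|\ \text{ for all }Z\in\Hc\quad\Longrightarrow\quad\nu(B')^2\le s_1^2+s_2^2 .
\end{equation}

\begin{lemma}[Short step]\label{lem:short}
Suppose $\nu(B)\le1/8$. Replacing $g$ by $(I-Y/2)g$ does not increase $f$, and it decreases $\nu^2$ by at least $h^2/2$.
\end{lemma}

\begin{proof}
Let $q=I-Y/2$. The new tuple is $B'=qBq^{-1}=B+E$, where $E=-\frac12Kq^{-1}$. Since $\|Y\|\le1/8$, we have $\|I-q^{-1}\|_{\rm op}\le1/15$. Hence
\[
\|E\|\le\tfrac8{15}h,\qquad\|K+2E\|\le\tfrac1{15}h,\qquad\|K+E\|\le\tfrac9{15}h .
\]
By \eqref{eq:quad} and \eqref{eq:newton},
\[
\ip{\mu(B')}Z=\ip YZ+\ip{K+2E}{[Z,B']}-\ip{K+E}{[Z,E]} .
\]
The last term is at most $h^2\|Z\|$ in absolute value. So \eqref{eq:test} gives
\[
\nu(B')^2\le(\|Y\|+h^2)^2+h^2/225\le\|Y\|^2+h^2/2 .
\]

The new point is $g^*e^Zg$ with $Z=2\log q$. In an eigenbasis of $Y$ we have $z_i-z_j=-c_{ij}(y_i-y_j)$ with $16/17\le c_{ij}\le16/15$. Also $|z_i-z_j|\le4/15$ and $\ip YZ\le0$. By \eqref{eq:newton}, $\ip{\mu(B)}Z\le-\frac{16}{17}h^2$. For $|x|\le4/15$ we have $e^x-1-x\le0.6x^2$. So \eqref{eq:exp} bounds the change in $f$ by $-\frac{16}{17}h^2+0.6(\frac{16}{15})^2h^2\le0$.
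\end{proof}

The short step stalls when $h$ is small, that is, when $Y$ almost commutes with $B$. For that case we fix
\[
\gamma=\frac1{80\,n^{3/2}}
\]
and define the \emph{long step} as follows.

\begin{enumerate}
\item \emph{Split.} Change the frame by Jacobi rotations until the off-diagonal part of $Y$ has norm at most $\gamma^3/(1+\|B\|)$. Sort the diagonal entries of $Y$ and find the largest gap. Let $P$ be the coordinate projection onto the entries above it, and let $Q=I-P$. Write
\[
B=C_0+U+R_0,\qquad C_0=PBP+QBQ,\quad U=PBQ,\quad R_0=QBP .
\]
\item \emph{Refine.} Let $\Uc=\{w\in\Gc:w=QwP\}$. For $j=0,1,\dots$, find $w_j\in\Uc$ minimizing $\|R_j+[w_j,C_j]\|$, and put $T_j=-[w_j,C_j]$. If $\|T_j\|\le\frac\gamma4\|R_j\|$, stop and put $J=j$. Otherwise let
\[
C_{j+1}=C_j+[w_j,U],\qquad R_{j+1}=R_j-T_j-w_jUw_j .
\]
\item \emph{Stretch.} Let $u=\sum_{j<J}w_j$ and $\sigma=\sqrt\gamma/\|R_J\|$. Replace $g$ by $(\sigma^{-1}P+Q)(I+u)g$.
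\end{enumerate}

\begin{lemma}[Long step]\label{lem:long}
Suppose $1/16\le\nu(B)\le1/8$ and $h\le\gamma^3$. Let $D\ge1$, and suppose that $\cond(X')\le e^D$ whenever $f(X')\le f(X)$. Then the long step is well defined, and it uses $O(n^2\log(n+\|B\|))$ rotations and $O(\log(2D))$ least-squares solves. It does not increase $f$, and it decreases $\nu^2$ by at least $\gamma^2$.
\end{lemma}

\begin{proof}[Proof sketch]
Appendix~\ref{app:long} contains the full proof, which has three main points.

First, $Y$ has a spectral gap and almost commutes with $B$, so $U$ and $R_0$ are small. For $w\in\Uc$ we use the identity
\[
\|[w,B]\|^2-\|[w^*,B]\|^2=\ip{\mu(B)}{[w^*,w]} .
\]
The gap makes the right side positive, up to a small error, and this gives $\|[w,C_j]\|\ge\sqrt\gamma\|w\|$. So the least-squares problems are well conditioned, however large $B$ is.

Second, $\|R_j\|$ decreases quadratically until the loop stops. It cannot fall below $e^{-D}\sqrt\gamma/3$, because stretching would then reach a point of smaller value outside the sublevel set.

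Third, when the loop stops, $R_J$ is almost orthogonal to $[\Uc,C_J]$. Stretching it to norm $\sqrt\gamma$ therefore has essentially one effect on the gradient: it moves trace $\gamma$ from above the gap to below it. This lowers the potential.
\end{proof}

\subsection{Convergence Rate Analysis}

The full method keeps a frame $g$ and a scale $\lambda>0$. It applies the two steps to $f/\lambda$, whose data in the current frame are $B=\lambda^{-1/2}gAg^{-1}$ and $\Theta/\lambda$. Start with $g=I$ and $\lambda=8\|\nabla f(I)\|$. While $\|\nabla f(X)\|>\eps$, solve \eqref{eq:newton} and do one of the following.
\begin{itemize}
\item If $\nu\le1/16$, halve $\lambda$.
\item If $\nu>1/16$ and $h>\gamma^3$, take a short step.
\item Otherwise, take a long step.
\end{itemize}

\paragraph{Bounded sublevel sets.} A balanced function is invariant under $X\mapsto cX$, so we measure its sublevel sets by condition number. The method does not need to know $D$.

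\begin{theorem}\label{thm:core}
Let $f$ be a balanced trace--determinant function of size $S$. Let $D\ge1$ and $0<\eps<1$. Suppose $\cond(X)\le e^D$ whenever $f(X)\le f(I)$. Then the method returns a point with $f(X)\le f(I)$ and $\|\nabla f(X)\|\le\eps$. It takes $O(n^9\log(nSD/\eps))$ iterations and $m\,n^{O(1)}\log^2(SD/\eps)$ operations.
\end{theorem}

\begin{proof}
If $n=1$, then $f$ is constant, so assume $n\ge2$. Initially $\nu\le\|\mu(B)\|=1/8$. Halving $\lambda$ doubles the numerator in \eqref{eq:nu} and does not decrease the denominator, so it at most doubles $\nu$. By Lemmas~\ref{lem:short} and \ref{lem:long}, the inequalities $\nu\le1/8$ and $f(X)\le f(I)$ hold throughout. Every short or long step lowers $\nu^2$ by at least $\gamma^6/2$. So there are $O(n^9)$ steps between two halvings.

Since $f(X)\le f(I)$ and $\tr\Theta=0$,
\[
\|gAg^{-1}\|^2\le\|A\|^2+\ip\Theta{\log X}\le W:=2\sqrt n\,SD .
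\]
By \eqref{eq:nu}, $\|\mu(B)\|\le\nu(1+2\|B\|)$. Hence $\|\nabla f(X)\|\le(\lambda+2\sqrt{\lambda W})/8$, and the method has stopped by the time $\lambda\le\eps^2/W$. Initially $\lambda\le16S$, so there are $O(\log(W/\eps))$ halvings.

While the method runs, $\|B\|^2\le W/\lambda\le W^2/\eps^2$. By Lemma~\ref{lem:long}, an iteration therefore costs $m\,n^{O(1)}\log(W/\eps)$ operations.
\end{proof}

\paragraph{Arbitrary trace--determinant functions.} A very small regularizer removes both hypotheses on $f$. For a positive integer $N$, define
\[
f_N(X)=f(X)+2^{-N}(\tr X+\tr X^{-1}),\qquad\Lambda=2\log(2^{N+2}nS).
\]

\begin{theorem}\label{thm:reg}
Let $f$ be any trace--determinant function of size $S$, and let $0<\eps<1$.
\begin{enumerate}
\item[(a)] Given $N$, we can find $X$ with $f_N(X)\le f_N(I)$, $\|\log X\|_{\rm op}\le\Lambda$ and $\|\nabla f_N(X)\|\le\eps$, using $m\,n^{O(1)}\log^2(SN/\eps)$ operations.
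\item[(b)] Given $D\ge1$, we can find $X$ with $f(X)\le\min_{d(I,X')\le D}f(X')+\eps$, using $m\,n^{O(1)}\log^2(SD/\eps)$ operations.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $s=\|\log X\|_{\rm op}$. We have $f_N(X)\ge2^{-N}e^s-\sqrt n\,Ss$ and $f_N(I)\le S+n$. So $f_N(X)\le f_N(I)$ implies
\[
e^s\le2^{N+1}nS(1+s)\le2^{N+2}nS\,e^{s/2},
\]
which gives $s\le\Lambda$.

Add a $1\times1$ block $x_0$, and put $\hat f(x_0,X)=f_N(X/x_0)$. This is a balanced trace--determinant function of size $O(nS)$. It has $\theta_0=-\tr\Theta$ and $2n$ additional matrices $2^{-N/2}e_ie_0^*$ and $2^{-N/2}e_0e_i^*$. The factor $2^{-N/2}$ is computed by repeated squaring. On the initial sublevel set of $\hat f$ the condition number is at most $e^{2\Lambda}$. Apply Theorem~\ref{thm:core} and return $X/x_0$. The gradient of $f_N$ at this point is a component of the gradient of $\hat f$.

(b) Run (a) with tolerance $\eps'$. For $d(I,X')\le D$, inequality \eqref{eq:cvx} gives
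\[
f(X)\le f_N(X)\le f(X')+2ne^D2^{-N}+\eps'(\sqrt n\,\Lambda+D).
\]
Choose $N=O(D+\log(2n/\eps))$ and $\eps'$ so that each error term is at most $\eps/2$.
\end{proof}

\paragraph{Matrix geometric programs.} We now treat \eqref{eq:main}. We place the nonlinearity of $\varphi$ in a Euclidean saddle-point problem and use Theorem~\ref{thm:reg} as its oracle. We need the following result on accuracy certificates, due to \citet{NOR10}. A short proof is in Appendix~\ref{app:cert}.

\begin{lemma}\label{lem:cert}
Let $\Omega\subset\mathbb R^q$ be a full-dimensional box, with $q\ge2$. Let $\Phi:\Omega\to\mathbb R^q$ be any map with $|\ip{\Phi(x)}{x'-x''}|\le M$ for all $x,x',x''\in\Omega$, and let $0<\eps<M$. With $\poly(q,\log(2M/\eps))$ evaluations of $\Phi$ and operations, we can find points $x_t\in\Omega$ and a probability vector $(\xi_t)$ such that
\[
\sum_t\xi_t\ip{\Phi(x_t)}{x_t-x}\le\eps\qquad\text{for all }x\in\Omega .
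\]
\end{lemma}

\begin{theorem}\label{thm:general}
In \eqref{eq:main}, let every $A_a$ be nonzero, and let $\varphi$ be $L$-Lipschitz in the $\ell_1$ norm. Given $D\ge1$ and $0<\eps<L$, a deterministic algorithm finds $X$ with
\[
F(X)\le\min_{d(I,X')\le D}F(X')+\eps
\]
using $\poly(n,m,\log(2LD/\eps))$ operations. The bound does not depend on the entries of the matrices $A_a$.
\end{theorem}

\begin{proof}
By scaling $\varphi$ and shifting its arguments, assume $L=1$ and $\|A_a\|=1$. Let $X_\star$ minimize $F$ on the ball. Define
\begin{gather*}
\ell_a(X,X')=\log\tr(XA_aX'^{-1}A_a^*),\qquad\delta_v(X)=\log\det X_v,\\
\Psi(X,X')=\tr(XX'^{-1})-\log\det(XX'^{-1})-n .
\end{gather*}
All of these are g-convex on $\Mc\times\Mc$. Put $r=2nD$, so that $|\ell_a(X_\star,X_\star)|\le r$ and $|\delta_v(X_\star)|\le r$. Put $\beta=3m^2/\eps$. Let
\[
\rho(X,X')=2^{-N}\big(\tr(e^rX)+\tr(e^rX)^{-1}+\tr X'+\tr X'^{-1}\big),
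\]
where $N=O(r+\log(1/\eps))$ is chosen so that $\rho(X_\star,X_\star)\le\eps$.

For $(y,z)\in[-r,r]^{m+k}$ and $(\alpha,\theta)\in[\eps/m,1]^m\times[-1,1]^k$, consider
\[
\Lc=\varphi(y,z)+\sum_a\alpha_a\big(e^{\ell_a(X,X')-y_a}-1\big)+\ip\theta{\delta(X)-z}+\beta\Psi(X,X')+\rho(X,X') .
\]
This function is jointly g-convex in $(X,X',y,z)$ and affine in $(\alpha,\theta)$. At the comparison point $(X_\star,X_\star,\ell(X_\star,X_\star),\delta(X_\star))$, it is at most $F(X_\star)+\eps$ for all $(\alpha,\theta)$.

\emph{The oracle.} Fix $x=(y,z,\alpha,\theta)$. As a function of $(e^rX,X')$, the Lagrangian $\Lc$ equals $f_N$ plus a constant, for a trace--determinant function $f$ in dimension $2n$. Since $\alpha_ae^{-y_a-r}\le1$, the size of $f$ is $\poly(n,m,1/\eps)$. Theorem~\ref{thm:reg}(a) gives a pair $(X,X')$ within distance $\poly(n,m,D,1/\eps)$ of $(X_\star,X_\star)$. We choose the tolerance so that the gradient norm times this distance is at most $\eps$. At this pair, set
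\[
\Phi(x)=\big(\partial_{y,z}\Lc,\ -\partial_{\alpha,\theta}\Lc\big).
\]
The bounds $f_N\le f_N(I)$ and $\|\log(\cdot)\|_{\rm op}\le\Lambda$ in Theorem~\ref{thm:reg}(a) show that $\sum_a\alpha_ae^{\ell_a-y_a}$ and $\|\delta(X)\|$ are at most $\poly(n,m,D,1/\eps)$. Since $\alpha_a\ge\eps/m$, so is $\|\Phi(x)\|$.

\emph{Averaging.} Apply Lemma~\ref{lem:cert} to $\Phi$. Let $\pi_t=(X_t,X'_t,y_t,z_t)$ be the primal points obtained, let $\pi_\star$ be the comparison point, and let $x=(y_\star,z_\star,\alpha,\theta)$ with $(\alpha,\theta)$ arbitrary. Joint convexity in $\pi$ and affinity in $(\alpha,\theta)$ give
\[
\Lc(\pi_t;\alpha,\theta)-\Lc(\pi_\star;\alpha_t,\theta_t)\le\ip{\Phi(x_t)}{x_t-x}+\eps .
\]
Discard the indices with $\xi_t=0$. Average the points $\pi_t$ along geodesics, as in \citet{ZS16}: at step $t$, move a fraction $\xi_t/(\xi_1+\dots+\xi_t)$ of the way toward $\pi_t$. By induction, the result $\bar\pi=(\bar X,\bar X',\bar y,\bar z)$ satisfies Jensen's inequality. Hence
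\begin{equation}\label{eq:saddle}
\Lc(\bar\pi;\alpha,\theta)\le F(X_\star)+3\eps\qquad\text{for all }(\alpha,\theta).
\end{equation}

\emph{Removing the penalties.} Let $s$ be the largest absolute value of the logarithm of an eigenvalue of $\bar X\bar X'^{-1}$. Then $\ell_a(\bar X,\bar X)\le\ell_a(\bar X,\bar X')+s$. Also
\[
\Psi(\bar X,\bar X')\ge e^{-s}+s-1\ge\tfrac13\min\{s,s^2\},
\]
so $\beta\Psi\ge ms-\eps$. Take $\alpha_a=1$ if $\ell_a(\bar X,\bar X')>\bar y_a$, and $\alpha_a=\eps/m$ otherwise. Let $\theta$ be the sign vector of $\delta(\bar X)-\bar z$. Then
\[
\Lc(\bar\pi;\alpha,\theta)\ge\varphi(\bar y,\bar z)+\sum_a\big(\ell_a(\bar X,\bar X)-\bar y_a\big)_++\|\delta(\bar X)-\bar z\|_1-2\eps\ge F(\bar X)-2\eps .
\]
The last step uses that $\varphi$ is $1$-Lipschitz and nondecreasing in its first $m$ arguments. With \eqref{eq:saddle}, this gives $F(\bar X)\le F(X_\star)+5\eps$. Replace $\eps$ by $\eps/5$.
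\end{proof}

\section{Applications}

Theorem~\ref{thm:general} applies directly to robust covariance estimation. With an extra $1\times1$ block $x_0$, the term $\log(a^*X^{-1}a)$ is the log-trace $\log(x_0\,a^*X^{-1}a)$ minus $\log x_0$. So the Tyler and Student-$t$ likelihoods have the form \eqref{eq:main}. So does the Kronecker model with terms $\log\tr(X_1A_aX_2^{-1}A_a^*)$.

For rational inputs we can eliminate $D$ altogether, because even a crude exponential bound on it now suffices. In this section $b$ is the total bit length of the input, with matrices written densely, and $0<\eps<1$. In the complex case, rational means that real and imaginary parts are rational.

\begin{lemma}\label{lem:rational}
Let $f$ be a trace--determinant function with rational data. Then $f$ is bounded below if and only if $\inf\|\nabla f\|=0$. In that case we can find $X$ with $f(X)\le\inf f+\eps$, and compute $\inf f$ to additive error $2\eps$, using $\poly(b,\log(1/\eps))$ operations.
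\end{lemma}

\begin{proof}
If $f$ is bounded below, Ekeland's principle gives $\inf\|\nabla f\|=0$. Conversely, assume $\inf\|\nabla f\|=0$.

We use the following bound \citep{BR10}. Suppose an integer polynomial of degree $e\ge2$ in $q$ variables has coefficients of at most $\tau$ bits and has a real zero. Then it has a real zero of norm at most $2^{\tau e^{O(q)}}$. We apply this, after clearing denominators, to
\[
\|gg'-I\|^2+\big(\|\mu(gAg')\|^2+s^2-4^{-j}\big)^2,\qquad g,g'\in\Gc,\ s\in\mathbb R .
\]
This polynomial has degree at most $16$ in $O(n^2)$ real variables. We obtain points $X^{(j)}=g^*g$ with
\[
\|\nabla f(X^{(j)})\|\le2^{-j},\qquad d(I,X^{(j)})\le D_j:=(b+j)\,2^{O(n^2)} .
\]
By \eqref{eq:cvx}, $\limsup_jf(X^{(j)})\le\inf f$, and $f(X^{(j)})-f(X^{(j+1)})\le2^{-j}(D_j+D_{j+1})$. Summing shows that $\inf f$ is finite and that $f(X^{(j)})-\inf f=O(2^{-j}D_j)$. This is at most $\eps/2$ for some $j=O(n^2+\log(b/\eps))$.

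Now apply Theorem~\ref{thm:reg}(b) with $D=D_j$ and accuracy $\eps/2$. Both $\log S$ and $\log D_j$ are polynomial in $b$ and $\log(1/\eps)$.

To evaluate $f(X)$, approximate $\log x$ by $2^i(x^{2^{-i}}-1)$, which takes $i$ square roots. The error is at most $2^{-i}\log^2x$ once $2^i\ge|\log x|$. Since $|\log\det X_v|\le n\Lambda$, a polynomial value of $i$ suffices.
\end{proof}

\paragraph{Brascamp--Lieb constants.} Let $B_j:\mathbb R^d\to\mathbb R^{d_j}$ be surjective linear maps, and let $p_j>0$. The constant $\mathrm{BL}(B,p)$ is the least $C$ such that
\[
\int\prod_j\phi_j(B_jx)^{p_j}\,dx\le C\prod_j\Big(\int\phi_j\Big)^{p_j}
\]
for all nonnegative integrable functions $\phi_j$.

\begin{corollary}\label{cor:bl}
Let $B$ and $p$ be rational, with the exponents written in binary. If $\mathrm{BL}(B,p)$ is finite, then its logarithm can be computed deterministically to additive error $\eps$ with $\poly(b,\log(1/\eps))$ operations.
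\end{corollary}

\begin{proof}
By the theorem of \citet{Lie90},
\[
-2\log\mathrm{BL}(B,p)=\inf_{Z_j\succ0}\Big\{\log\det\Big(\sum_jp_jB_j^*Z_jB_j\Big)-\sum_jp_j\log\det Z_j\Big\}.
\]
For $W\succ0$ we have $\log\det W=\min_{X_0\succ0}\{\tr(WX_0^{-1})+\log\det X_0\}-d$. Substituting $X_j=p_jZ_j$, the infimum becomes $\inf f-d+\sum_jp_jd_j\log p_j$, where
\[
f(X)=\sum_j\tr(X_jB_jX_0^{-1}B_j^*)+\log\det X_0-\sum_jp_j\log\det X_j .
\]
Apply Lemma~\ref{lem:rational}.
\end{proof}

\paragraph{Operator scaling with prescribed marginals.} Let $A_1,\dots,A_m$ be complex matrices of a common shape. Let $p$ and $q$ be positive nonincreasing vectors. An \emph{$\eps$-scaling} is a pair of invertible matrices $(g_1,g_2)$ for which $B_a=g_1A_ag_2^{-1}$ satisfies
\[
\Big\|\sum_aB_aB_a^*-\diag(p)\Big\|\le\eps,\qquad\Big\|\sum_aB_a^*B_a-\diag(q)\Big\|\le\eps .
\]
We call it \emph{triangular} if $g_1$ is lower triangular and $g_2$ is upper triangular.

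\begin{corollary}\label{cor:op}
Let $A$, $p$ and $q$ be rational. If triangular scalings of every accuracy exist, then an $\eps$-scaling can be found deterministically with $\poly(b,\log(1/\eps))$ operations. If unrestricted scalings of every accuracy exist, then the same bound holds for a randomized algorithm with constant success probability.
\end{corollary}

\begin{proof}
Write $W_{[i]}$ for the leading $i\times i$ submatrix of $W$, and extend $p$ and $q$ by a final zero. Define
\[
G(X_1,X_2)=\sum_a\tr(X_1A_aX_2^{-1}A_a^*)+\sum_i(p_i-p_{i+1})\log\det(X_1^{-1})_{[i]}+\sum_i(q_i-q_{i+1})\log\det(X_2)_{[i]} .
\]
Take triangular frames $g_1$ and $g_2$, which Cholesky factorization provides. In these frames,
\[
\nabla G=\Big(\sum_aB_aB_a^*-\diag(p),\ \diag(q)-\sum_aB_a^*B_a\Big).
\]
So the hypothesis says that $\inf\|\nabla G\|=0$, and it suffices to make $\|\nabla G\|\le\eps$.

Fix $c>0$. Up to an additive constant, $c\log\det W$ is the minimum over $V\succ0$ of $\tr(VW)-c\log\det V$, and also of $\tr(WV^{-1})+c\log\det V$. Use the first formula for the minors of $X_1^{-1}$ and the second for those of $X_2$. Up to a constant, this writes $G$ as a partial minimum of a rational trace--determinant function $f$. At the optimal auxiliary blocks, $\|\nabla f\|=\|\nabla G\|$. So Lemma~\ref{lem:rational} gives a point with $G\le\inf G+\eps'$, for any chosen $\eps'<1$.

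Comparing this point with $(X_1/e,X_2)$ shows $\|B\|^2\le2(1+\sum_ip_i)$. Consider a unit-speed geodesic from it, for time at most $1$. By \eqref{eq:exp}, the trace term has second derivative at most $4e^2\|B\|^2$. By the Cauchy--Binet formula, each minor is a nonnegative combination of exponentials $e^{ts}$ with $s^2$ at most the dimension. So the second derivative of $G$ is at most some $\beta=2^{O(b)}$ with $\beta\ge1$. If $\|\nabla G\|>\eps$, a step of length $\eps/\beta$ would lower $G$ by more than $\eps^2/(2\beta)$. Hence $\eps'=\eps^2/(2\beta)$ suffices.

For the second statement we use the known reduction to the triangular case \citep{Fra18,BFGOWW18}. Multiply $A$ on the left and right by random integer matrices with $\poly(b)$-bit entries. If $A$ has scalings of every accuracy, then with constant probability the new tuple has triangular scalings of every accuracy.
\end{proof}

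\section{Discussion}

The lower bounds that followed \citet{ZS16} show that an algorithm which sees only values and gradients must pay for distance. We have shown that matrix geometric programs avoid this cost. When local progress stalls, the data have an almost invariant subspace. Computing that subspace to high precision is a well-conditioned algebraic problem, and its solution gives a direction that can be followed very far. Our results are theoretical: we have not optimized the exponents of $n$, and we have not run experiments.

\subsection{Future Directions}

\begin{itemize}
\item Our traces couple at most two matrix variables. Tensor scaling couples three or more, and the largest-gap argument does not apply to it. A polynomial bound for general group actions \citep{BFGOWW19} is not settled here.
\item Our algorithms manipulate very long numbers when $D$ is large. The bit complexity of approximating only the optimal value, such as a Brascamp--Lieb constant, is a separate question.
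\item The diameter enters Lemma~\ref{lem:long} only through the length of the refinement loop. A finite procedure in place of that loop might remove the dependence on $D$ entirely.
\end{itemize}

\begin{thebibliography}{99}\small
\bibitem[Allen-Zhu et al.(2018)]{AGLOW18} Z. Allen-Zhu, A. Garg, Y. Li, R. Oliveira and A. Wigderson. Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing. \emph{STOC}, 2018.
\bibitem[arXiv:2612.25727(2026)]{Ell26} A polynomial linearly-convergent ellipsoid search algorithm for Riemannian optimization on locally symmetric manifolds. arXiv:2612.25727, 2026.
\bibitem[Basu and Roy(2010)]{BR10} S. Basu and M.-F. Roy. Bounding the radii of balls meeting every connected component of semi-algebraic sets. \emph{J. Symbolic Comput.}, 45, 2010.
\bibitem[Boyd et al.(2007)]{BKVH07} S. Boyd, S.-J. Kim, L. Vandenberghe and A. Hassibi. A tutorial on geometric programming. \emph{Optim. Eng.}, 8, 2007.
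\bibitem[B\"urgisser et al.(2018)]{BFGOWW18} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter and A. Wigderson. Efficient algorithms for tensor scaling, quantum marginals, and moment polytopes. \emph{FOCS}, 2018.
\bibitem[B\"urgisser et al.(2019)]{BFGOWW19} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter and A. Wigderson. Towards a theory of non-commutative optimization. \emph{FOCS}, 2019.
\bibitem[Criscitiello(2026)]{Cri26} C. Criscitiello. Tight lower bounds for Lipschitz geodesically convex optimization on hyperbolic space. arXiv:2610.26815, 2026.
\bibitem[Criscitiello and Boumal(2022)]{CB22} C. Criscitiello and N. Boumal. Negative curvature obstructs acceleration for strongly geodesically convex optimization, even with exact first-order oracles. \emph{COLT}, 2022.
\bibitem[Criscitiello and Boumal(2023)]{CB23} C. Criscitiello and N. Boumal. Curvature and complexity: better lower bounds for geodesically convex optimization. \emph{COLT}, 2023.
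\bibitem[Criscitiello et al.(2023)]{CMB23} C. Criscitiello, D. Mart\'inez-Rubio and N. Boumal. Open problem: polynomial linearly-convergent method for geodesically convex optimization? \emph{COLT}, 2023.
\bibitem[Criscitiello et al.(2026)]{CNW26} C. Criscitiello, H. Nieuwboer and M. Walter. Negative curvature obstructs the existence of good barriers for interior-point methods. arXiv:2604.07319, 2026.
\bibitem[Dadush and Ramachandran(2024)]{DR24} D. Dadush and A. Ramachandran. Strongly polynomial frame scaling to high precision. \emph{SODA}, 2024.
\bibitem[Franks(2018)]{Fra18} C. Franks. Operator scaling with specified marginals. \emph{STOC}, 2018.
\bibitem[Garg et al.(2018)]{GGOW18} A. Garg, L. Gurvits, R. Oliveira and A. Wigderson. Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling. \emph{Geom. Funct. Anal.}, 28, 2018.
\bibitem[Hirai et al.(2023)]{HNW23} H. Hirai, H. Nieuwboer and M. Walter. Interior-point methods on manifolds: theory and applications. \emph{FOCS}, 2023.
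\bibitem[King(1994)]{Kin94} A. D. King. Moduli of representations of finite dimensional algebras. \emph{Quart. J. Math.}, 45, 1994.
\bibitem[Kirwan(1984)]{Kir84} F. Kirwan. \emph{Cohomology of Quotients in Symplectic and Algebraic Geometry}. Princeton, 1984.
\bibitem[Lieb(1990)]{Lie90} E. H. Lieb. Gaussian kernels have only Gaussian maximizers. \emph{Invent. Math.}, 102, 1990.
\bibitem[Linial et al.(2000)]{LSW00} N. Linial, A. Samorodnitsky and A. Wigderson. A deterministic strongly polynomial algorithm for matrix scaling and approximate permanents. \emph{Combinatorica}, 20, 2000.
\bibitem[Mishchenko(2023)]{Mis23} K. Mishchenko. Regularized Newton method with global $O(1/k^2)$ convergence. \emph{SIAM J. Optim.}, 33, 2023.
\bibitem[Nemirovski et al.(2010)]{NOR10} A. Nemirovski, S. Onn and U. Rothblum. Accuracy certificates for computational problems with convex structure. \emph{Math. Oper. Res.}, 35, 2010.
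\bibitem[Ness(1984)]{Nes84} L. Ness. A stratification of the null cone via the moment map. \emph{Amer. J. Math.}, 106, 1984.
\bibitem[Sra and Hosseini(2015)]{SH15} S. Sra and R. Hosseini. Conic geometric optimization on the manifold of positive definite matrices. \emph{SIAM J. Optim.}, 25, 2015.
\bibitem[Sra et al.(2018)]{SVY18} S. Sra, N. Vishnoi and O. Y{\i}ld{\i}z. On geodesically convex formulations for the Brascamp--Lieb constant. \emph{APPROX/RANDOM}, 2018.
\bibitem[Stewart(1973)]{Ste73} G. W. Stewart. Error and perturbation bounds for subspaces associated with certain eigenvalue problems. \emph{SIAM Review}, 15, 1973.
\bibitem[Straszak and Vishnoi(2019)]{SV19} D. Straszak and N. Vishnoi. Maximum entropy distributions: bit complexity and stability. \emph{COLT}, 2019.
\bibitem[Wiesel(2012)]{Wie12} A. Wiesel. Geodesic convexity and covariance estimation. \emph{IEEE Trans. Signal Process.}, 60, 2012.
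\bibitem[Wu et al.(2026)]{Wu26} W. Wu, H. Zhang, C. Zhang, Y. Li, C. Zheng, C. Fang, H. Li and Z. Lin. Geodesically convex optimization in hyperbolic space: matching lower bounds. arXiv:2610.12184, 2026.
\bibitem[Zhang and Sra(2016)]{ZS16} H. Zhang and S. Sra. First-order methods for geodesically convex optimization. \emph{COLT}, 2016.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:long}}\label{app:long}

We assume the hypotheses of Lemma~\ref{lem:long} throughout. Put $\eta=\gamma^2$. Since $n\ge2$, we have $\sqrt\gamma\le1/15$. Also $h\le\gamma^3\le\eta$.

A block-diagonal unitary change of frame conjugates $B$ and $Y$, and it preserves $X$ and $\nu$. A Jacobi rotation on a largest off-diagonal entry multiplies the squared off-diagonal norm by at most $1-2/n^2$. So the splitting takes $O(n^2\log(n+\|B\|))$ rotations, and each uses only arithmetic and square roots. From now on we work in the rotated frame.

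\begin{lemma}\label{lem:gap}
There is a real $t$ with $PYP\succeq(t+\gamma)P$ and $QYQ\preceq(t-\gamma)Q$. Moreover, $\|U\|^2+\|R_0\|^2\le\eta^2$ and $\ip\Theta P\le-\gamma$.
\end{lemma}

\begin{proof}
Taking $Z=I$ in \eqref{eq:newton} gives $\tr Y=-\tr\Theta=0$. Let $\hat Y$ be the diagonal part of $Y$. It is traceless, and $\|\hat Y\|\ge1/16-2\gamma^3\ge1/20$. So its entries span an interval of length at least $1/(20\sqrt n)$, and the largest gap is at least $4\gamma$. Let $t$ be the midpoint of that gap. The two matrix inequalities follow from $\|Y-\hat Y\|\le\gamma$.

Next, $\|[\hat Y,B]\|\le h+2\|Y-\hat Y\|\|B\|\le3\gamma^3$. Comparing entries gives $\|[P,B]\|\le\|[\hat Y,B]\|/(4\gamma)\le\eta$. Since $[P,B]=U-R_0$, this proves the bound on $U$ and $R_0$.

Let $i$ be the rank of $P$. The gap and $\tr\hat Y=0$ give $\ip YP\ge4\gamma\,i(n-i)/n\ge2\gamma$. By the definition of $\mu$ and \eqref{eq:newton},
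\[
\ip\Theta P=\|U\|^2-\|R_0\|^2-\ip YP-\ip K{[P,B]}\le2\eta^2-2\gamma\le-\gamma .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:inj}
For every $w\in\Uc$ and every tuple $C$ with $\|C-C_0\|\le\eta$,
\[
\|[w,C]\|\ge\sqrt\gamma\,\|w\|,\qquad\|[w^*,B]\|\le\|[w,B]\|+2h\|w\| .
\]
\end{lemma}

\begin{proof}
Assume $\|w\|=1$. Put $a=\|[w,B]\|$, $c=\|[w^*,B]\|$ and $Z=w^*w-ww^*\in\Hc$. The Jacobi identity gives
\[
[Z,B]=[w^*,[w,B]]-[w,[w^*,B]] .
\]
Hence $\ip B{[Z,B]}=a^2-c^2$ and $\|[Z,B]\|\le2(a+c)$.

Each diagonal block of $Z$ is traceless, so $\ip\Theta Z=0$. The matrices $w^*w$ and $ww^*$ are positive semidefinite with trace one, and they are supported on $P$ and $Q$ respectively. So $\ip YZ\ge2\gamma$ by Lemma~\ref{lem:gap}. Now \eqref{eq:newton} yields $a^2-c^2\ge2\gamma-2h(a+c)$, that is,
\[
(a+h)^2\ge2\gamma+(c-h)^2 .
\]
It follows that $c\le a+2h$ and $a\ge\sqrt{2\gamma}-h$.

Since $[w,R_0]=0$, we have $[w,C]=[w,B]-[w,U]+[w,C-C_0]$. Its norm is at least $\sqrt{2\gamma}-5\eta\ge\sqrt\gamma$.
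\end{proof}

Put $u_j=\sum_{i<j}w_i$. The product of any two elements of $\Uc$ is zero. So $(I+u_j)^{-1}=I-u_j$, and block multiplication gives
\begin{equation}\label{eq:conj}
(I+u_j)B(I-u_j)=C_j+U+R_j,\qquad C_j=C_0+[u_j,U] .
\end{equation}
Here $C_j$ commutes with $P$, and $R_j=QR_jP$. The tuple $T_j$ is the orthogonal projection of $R_j$ onto $[\Uc,C_j]$.

\begin{lemma}\label{lem:gn}
For every index $j$ reached by the loop,
\[
\|u_j\|\le2\gamma^{3/2},\qquad\|C_j-C_0\|\le\eta,\qquad\|R_j\|\le2\eta .
\]
If the loop does not stop at $j$, then $\|R_j\|\le2^{1-2^j}\eta$.
\end{lemma}

\begin{proof}
For $j=0$ this follows from Lemma~\ref{lem:gap}. Assume the claims up to $j$, and suppose the loop does not stop at $j$.

By Lemma~\ref{lem:inj}, $\|w_i\|\le\|R_i\|/\sqrt\gamma$ for $i\le j$. Summing gives $\|u_{j+1}\|\le2\eta/\sqrt\gamma=2\gamma^{3/2}$. Hence $\|C_{j+1}-C_0\|\le4\gamma^{3/2}\eta\le\eta$. Also $\|w_jUw_j\|\le\gamma\|R_j\|^2$, so $\|R_{j+1}\|\le2\|R_j\|\le2\eta$.

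Let $w\in\Uc$. Since $R_j-T_j$ is orthogonal to $[w,C_j]$,
\[
\ip{R_{j+1}}{[w,C_{j+1}]}=\ip{R_j-T_j}{[w,[w_j,U]]}-\ip{w_jUw_j}{[w,C_{j+1}]} .
\]
Now $[w,[w_j,U]]=-wUw_j-w_jUw$ has norm at most $2\eta\|w\|\|w_j\|$. Moreover, $\|w\|\le\|[w,C_{j+1}]\|/\sqrt\gamma$ by Lemma~\ref{lem:inj}. So the right side is at most $3\gamma\|R_j\|^2\,\|[w,C_{j+1}]\|$. This proves $\|T_{j+1}\|\le\|R_j\|^2$.

If the loop does not stop at $j+1$, then
\[
\|R_{j+1}\|\le\frac4\gamma\|R_j\|^2\le8\gamma\cdot2^{1-2^{j+1}}\eta\le2^{1-2^{j+1}}\eta .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:descent}
Let $j$ be an index reached by the loop. If $\sigma\ge3$ and $\sigma\|R_j\|\le\sqrt\gamma$, then the frame $(\sigma^{-1}P+Q)(I+u_j)g$ defines a point $X'$ with $f(X')\le f(X)$. Consequently, $\|R_j\|\ge\sqrt\gamma\,e^{-D}/3$.
\end{lemma}

\begin{proof}
Write $u=u_j$. By \eqref{eq:conj}, the new tuple is $B'=C_j+\sigma^{-1}U+\sigma R_j$. Each block of $I+u$ has determinant one. So, by Lemma~\ref{lem:gap},
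\[
f(X')-f(X)=\|B'\|^2-\|B\|^2+2\ip\Theta P\log\sigma\le\|C_j\|^2-\|C_0\|^2+\gamma-2\gamma\log\sigma .
\]

Expanding \eqref{eq:conj} gives $[u,B]=[u,U]+R_j-R_0+uUu$, which has norm at most $5\eta$. Lemma~\ref{lem:inj} then gives $\|[u^*,B]\|\le6\eta$. The tuple $[u,U]$ commutes with $P$, so it is orthogonal to $U$ and $R_0$. Therefore
\[
\|C_j\|^2-\|C_0\|^2=2\ip{[u^*,B]}U+\|[u,U]\|^2\le13\eta^2\le\gamma .
\]
Hence $f(X')-f(X)\le2\gamma(1-\log\sigma)\le0$.

Both $X$ and $X'$ now have condition number at most $e^D$. Since $\|u\|\le1/2$,
\[
\sigma^2=\cond(\sigma^{-2}P+Q)\le\cond(X')\cond(X)\cond(I+u)^2\le9e^{2D}.
\]
If $R_j=0$, every $\sigma\ge3$ is admissible, which contradicts this bound. Otherwise $\sigma=\sqrt\gamma/\|R_j\|$ is admissible, because $\|R_j\|\le2\gamma^2$. This gives the last claim.
\end{proof}

If the loop does not stop at $j$, Lemmas~\ref{lem:gn} and \ref{lem:descent} give $2^{2^j}\le e^D$. So the loop stops at some $J=O(\log(2D))$. Also $R_J\ne0$, and the stretch does not increase $f$. It remains to bound the new potential.

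\begin{lemma}
The tuple $B'$ produced by the long step satisfies $\nu(B')^2\le\nu(B)^2-\gamma^2$.
\end{lemma}

\begin{proof}
Put
\[
R'=\sigma R_J,\qquad T'=\sigma T_J,\qquad B^\circ=C_J+\sigma^{-1}U,\qquad E=B^\circ-B .
\]
Then $B'=B^\circ+R'$, and
\[
\|R'\|=\sqrt\gamma,\qquad\|T'\|\le\tfrac14\gamma^{3/2},\qquad\|E\|\le2\eta,\qquad\|K+2E\|\le5\eta .
\]
Let $Z\in\Hc$. Applying \eqref{eq:quad} twice, together with \eqref{eq:newton}, gives
\[
\ip{\mu(B')}Z=\ip YZ+\ip{K+2E}{[Z,B]}+\ip E{[Z,E]}+2\ip{R'}{[Z,B^\circ]}+\ip{R'}{[Z,R']} .
\]

We have $Q[Z,B^\circ]P=[QZP,C_J]$, which lies in $[\Uc,C_J]$. Both $R'$ and $T'$ lie in the $(Q,P)$ block, and their difference is orthogonal to $[\Uc,C_J]$. Hence $\ip{R'}{[Z,B^\circ]}=\ip{T'}{[Z,B^\circ]}$.

The last term is $\ip\Delta Z$, where $\Delta\in\Hc$ is the block-diagonal part of $\sum_a(R'_aR_a'^*-R_a'^*R'_a)$. Substituting $B=B'-E-R'$ and $B^\circ=B'-R'$, we get
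\[
\ip{\mu(B')}Z=\ip{Y+\Delta}Z+\ip{K+2E+2T'}{[Z,B']}+e(Z),
\]
where
\[
e(Z)=\ip E{[Z,E]}-\ip{K+2E}{[Z,E+R']}-2\ip{T'}{[Z,R']} .
\]
The norm bounds above give
\[
|e(Z)|\le\big(28\eta^2+10\eta\sqrt\gamma+\gamma^2\big)\|Z\|\le2\gamma^2\|Z\|,\qquad\|K+2E+2T'\|\le\gamma/10 .
\]

The matrices $\sum_aR'_aR_a'^*$ and $\sum_aR_a'^*R'_a$ are positive semidefinite with trace $\gamma$. They are supported on $Q$ and $P$ respectively. So $\|\Delta\|^2\le2\gamma^2$, and Lemma~\ref{lem:gap} gives $\ip Y\Delta\le-2\gamma^2$. Thus $\|Y+\Delta\|^2\le\|Y\|^2-2\gamma^2$. Using \eqref{eq:test} and $\|Y\|\le1/8$,
\[
\nu(B')^2\le\big(\|Y+\Delta\|+2\gamma^2\big)^2+\frac{\gamma^2}{100}\le\|Y\|^2-\frac32\gamma^2+4\gamma^4+\frac{\gamma^2}{100}\le\nu(B)^2-\gamma^2 .\qedhere
\]
\end{proof}

This complet the proof of Lemma~\ref{lem:long}.

\section{Proof of Lemma~\ref{lem:cert}}\label{app:cert}

Rescale so that $\Omega=[-1,1]^q$, and run the central-cut ellipsoid method from the circumscribed ball. If the center lies outside $\Omega$, cut with a violated constraint. Otherwise record the center as $x_t$ and keep the halfspace $\{x:\ip{\Phi(x_t)}{x_t-x}\ge0\}$. If $\Phi(x_t)=0$, this single point already proves the lemma. Stop when the volume falls below $(\eps/2M)^q\operatorname{vol}\Omega$. This takes $O(q^2\log(2qM/\eps))$ steps.

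Suppose some $x\in\Omega$ had $\ip{\Phi(x_t)}{x_t-x}\ge\eps/2$ for all $t$. Then the box $x+\frac\eps{2M}(\Omega-x)$ would survive every cut, contradicting the volume bound. By the minimax theorem, some probability vector $\xi$ therefore satisfies
\[
\max_{x\in\Omega}\sum_t\xi_t\ip{\Phi(x_t)}{x_t-x}=\sum_t\xi_t\ip{\Phi(x_t)}{x_t}+\Big\|\sum_t\xi_t\Phi(x_t)\Big\|_1\le\frac\eps2 .
\]
The middle expression is an explicit convex function on the simplex, bounded by $M$ in absolute value. A second run of the ellipsoid method minimizes it to accuracy $\eps/2$. \qed

\end{document}
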